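\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\St}{\mathbb S}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\SLE}{\mathrm{SLE}(4)}
\newcommand{\CLE}{\mathrm{CLE}(4)}
\title{Contour lines of approximations\\ to the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h$ be a planar Gaussian free field with arbitrary boundary data. Approximate it either by convolution with a smooth, compactly supported probability density, or by projection onto the piecewise linear functions of any quasi-uniform triangulation. We prove that in the interior of the domain all the zero contour lines of the approximations converge in probability, as curves and without multiplicity, to a family of disjoint simple curves that depends only on $h$. For boundary values $\pm\lambda$ on two arcs, the family consists of the $\SLE$ level line and of certain nested $\CLE$ loops. For Delaunay triangulations we also prove uniform convergence of the chordal contour line up to the boundary. This extends the theorem of Schramm and Sheffield, which concerns one contour line on a periodic lattice. Their height gap lemma is not used.
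\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}

The two dimensional Gaussian free field (GFF) is too rough to have a zero set. Nevertheless, Schramm and Sheffield \cite{SS13} proved that it has a contour line. Give the field the boundary values $\lambda$ and $-\lambda$ on complementary arcs, where $\lambda=\sqrt{\pi/8}$, and project it onto the functions that are affine on the faces of a fine triangular lattice. Then the chordal zero line of the projection converges in probability to an $\SLE$ curve $\gamma$ determined by the field.

The discrete input to that theorem is the height gap lemma of \cite{SS09}. Its long proof uses the periodicity of the lattice and the maximum principle. Two questions remain. Does $\gamma$ arise from other approximations, such as a mollification of the field? And do the other contour lines converge, for arbitrary boundary data? The second question is raised in \cite[Section 6]{SS13}.

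We answer both questions in the interior of the domain, by a new approach to the height gap. Let $m_*$ be the least height such that paths on which the approximations exceed that height cannot approach a zero boundary, in any simply connected domain. An estimate on harmonic measure shows that $m_*$ is finite. If $m_*$ exceeded $\lambda$, then the symmetry $h\mapsto-h$ and an exact crossing formula would supply a local obstacle to such paths. Placing this obstacle at many scales would lower $m_*$, which is absurd.

\subsection{Notation and definitions}

We use the normalization of \cite{SS13}: the zero boundary GFF in a domain $O$ is the standard Gaussian of $H^1_0(O)$ with the inner product $(f,g)_\nabla=\int\nabla f\cdot\nabla g$. For a field $\phi$ and an open set $U$, we write $\phi=\phi^U+\phi_U$, where $\phi^U$ is the zero boundary part in $U$ and $\phi_U$ is harmonic in $U$. Throughout, $h=h^0+u$, where $h^0$ is a zero boundary GFF in the unit disc $\U$ and $u$ is a deterministic smooth function in $\U$. Harmonic functions $u$ give all boundary conditions, and adding a constant to $u$ gives the contour lines at other heights.

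A {\bf continuum} is a compact connected set. The distance between two curves is the uniform distance, minimized over parameterizations. The letters $c$ and $C$ denote positive constants whose values may change.

In the coupling of the GFF with nested $\CLE$, due to Miller and Sheffield (see \cite{ASW}), the boundary value changes by $\pm2\lambda$ across each loop. For a GFF with constant boundary value $\lambda$ or $-\lambda$, the {\bf contour loops} are those loops across which the boundary value changes sign. They are simple and disjoint, and only finitely many exceed any given diameter.

We say that $u$ is the {\bf two-arc} function if it is the bounded harmonic function with values $\lambda$ and $-\lambda$ on the lower and upper half circles. In that case $\gamma$ denotes the $\SLE$ level line of $h$ from $-1$ to $1$. It is determined by $h$, and given $\gamma$, the field is a GFF with boundary value $\lambda$ on one side and $-\lambda$ on the other \cite{SS13}.

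\subsection{GFF approximations and their contour lines}

Let $\psi_n:\U\to D_n$ be conformal maps with $\psi_n(0)=0$ and $|\psi_n'(0)|=1$, and let $\eps_n\to0$. We identify $\U$ with $D_n$ by means of $\psi_n$. We consider two kinds of approximation, each of the form $h_n=S_nh^0+u_n$.

\medskip\noindent{\bf Projection.} Fix $\kappa>0$. Suppose that $D_n$ is a Jordan polygon, triangulated by triangles of diameter at most $\eps_n$ and inradius at least $\kappa\eps_n$. Let $V_n$ be the space of continuous piecewise affine functions that vanish on $\partial D_n$, and let $S_n$ be the $(\cdot,\cdot)_\nabla$-orthogonal projection onto $V_n$. Let $u_n$ be any deterministic continuous piecewise affine functions that converge to $u$ locally uniformly in $\U$.

\medskip\noindent{\bf Mollification.} Fix a smooth probability density $\rho$ supported in the unit disc. No symmetry is required. Let $S_n$ be convolution in $D_n$ with $\eps_n^{-2}\rho(\cdot/\eps_n)$, and let $u_n=S_nu$. Then $h_n$ is defined on any given compact subset of $\U$ once $n$ is large.

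\medskip
In both cases the zero set of $h_n$ is almost surely a one dimensional manifold in the interior. Its compact arcs are the {\bf contour arcs}, and its closed components are the {\bf closed contours}.

If $e_x$ is the piecewise affine function equal to one at the vertex $x$ and zero at all other vertices, then the edge $xy$ has conductance $c_{xy}=-(e_x,e_y)_\nabla$. Conductances may be negative. The triangulation is {\bf Delaunay} if $c_{xy}\ge0$ for each edge with an interior endpoint; equivalently, the two angles opposite such an edge sum to at most $\pi$.

\subsection{Main results}

\begin{theorem}\label{t.all}
For every smooth $u$ there is a countable family $\Gamma=\Gamma(h)$ of disjoint simple curves in $\U$, whose arcs in any open set are determined by the restriction of $h$ to that set, with the following properties. For every sequence of projections or mollifications, every compact $\mathcal K\subset\U$ and every $\eta>0$:
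\begin{enumerate}
\item With probability tending to one, each contour arc (closed contour) of $h_n$ in $\mathcal K$ of diameter at least $\eta$ is within distance $\eta$ of an arc (a loop) of $\Gamma$. Conversely, each arc (loop) of $\Gamma$ in $\mathcal K$ of diameter at least $\eta$ is within distance $\eta$ of a contour arc (closed contour) of $h_n$.
\item The probability that $\mathcal K$ contains two disjoint contour arcs of $h_n$, of diameter at least $\eta$ and at Hausdorff distance at most $\eta'$, tends to zero as $n\to\infty$ and then $\eta'\to0$.
\item If $u\equiv\pm\lambda$, then $\Gamma$ is the family of contour loops of $h$. If $u$ is the two-arc function, then $\Gamma$ consists of $\gamma$ and of the contour loops on its two sides.
\end{enumerate}
\end{theorem}

By locality and absolute continuity, the third item identifies $\Gamma$ for every $u$. Our second result reaches the boundary.

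\begin{theorem}\label{t.chordal}
Consider projections on Delaunay triangulations, with $u$ the two-arc function. Suppose that $\psi_n(-1)$ and $\psi_n(1)$ are midpoints of boundary edges, and let $u_n$ be the discrete harmonic extension of the boundary values $\pm\lambda$. Then the zero contour line $\gamma_n$ of $h_n$ from $-1$ to $1$ converges in probability to $\gamma$, as a curve in $\overline\U$.
\end{theorem}

Since $\gamma$ is simple, the convergence is then also uniform in the capacity parameterization. Theorem 1.1 of \cite{SS13} is the case in which all the triangles are equilateral.

The results of \cite{SS09} concern the chordal line on periodic triangulations, with constant boundary values on two arcs. Miller \cite{Mi} extended the convergence to $\SLE$ to the Ginzburg--Landau lattice models, which are not Gaussian and are not treated here. Continuum level lines for general boundary data were constructed in \cite{WW,PW}. Aru, Lupu and Sep\'ulveda \cite{ALS2,ALS3} proved convergence of the first passage sets and sign clusters of the metric graph GFF. Those are different objects from the contour lines of the discrete field, whose excursion decomposition is the subject of a conjecture in \cite{ALS3}, but we rely on their results. We know of no earlier convergence theorem for the contour lines of mollifications or of nonperiodic triangulations, nor for the closed contours on the triangular lattice.

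Several of our methods are borrowed. Proposition \ref{p.cross} follows the exploration method of Ding and Li \cite{DL}; for the discrete GFF, tightness of bulk crossing heights is the subject of a recent preprint of Fang and Xu \cite{FX}. The counting in Section \ref{s.gap} is in the spirit of Kesten's pattern theorem \cite{Ke} and of the Aizenman--Grimmett argument \cite{AG}. The plan of contradicting an optimal constant recalls the work of Gwynne and Miller \cite{GM}. The crossing formula is due to Lupu and Werner \cite{LW}; see also \cite{LiW}.

\section{Local sets and local approximations}

\subsection{Locality}\label{ss.local}

\begin{lemma}\label{l.local}
Let $g$ be a zero boundary GFF in $O\subset\U$, and let $U\subset O$ be open. Then $S_ng_U\to g_U$ locally uniformly in $U$, in probability. Also $S_nf\to f$ locally uniformly for $f\in C_c^\infty(\U)$.
\end{lemma}

\begin{proof}
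This is clear for mollifications. For projections, let $v$ be $g_U$ or $f$. Then $v$ is smooth in $U$, and $v-S_nv$ is orthogonal to the elements of $V_n$ supported in $U$. For $U_0\Subset U_1\Subset U$, the interior estimate of Schatz and Wahlbin \cite{SW} gives
\begin{equation}\label{e.SW}
\sup_{U_0}|v-S_nv|\le C\eps_n^2\log(1/\eps_n)\|v\|_{C^2(U_1)}+C\|v-S_nv\|_{H^{-2}(U_1)} .
\end{equation}
Interpolation of smooth functions shows that $S_n$ converges strongly to the identity of $H^1_0(\U)$. The restriction map $H^1_0(\U)\to H^{-2}(U_1)$ is Hilbert--Schmidt, so the last term tends to zero in $L^2(\P)$.
\end{proof}

We now replace $S_n$ by a strictly local operator. Take a locally finite cover of $\U$ by discs $U_i\Subset\U$ of diameter at most $r$, with a subordinate partition of unity $\chi_i$, and consider
\[
\phi\mapsto\sum_i\chi_i\,\bigl(S_n\phi^{U_i}+\phi_{U_i}\bigr).
\]
Let $T_n$ be this operator with $r=r_n\to0$. By Lemma \ref{l.local} we can let $r_n$ decrease so slowly that $T_nh^0-S_nh^0\to0$ locally uniformly in probability. The operator $T_n$ is linear, has range $r_n$, and fixes harmonic functions. It applies to any field in a subdomain whose law is locally absolutely continuous with respect to the GFF. By absolute continuity, $T_nf\to f$ locally uniformly for smooth $f$. In particular $h_n-T_nh\to0$.

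Suppose that $\phi$ is such a field. The continua in a compact set form a compact space. So along a subsequence, the families of pairs $(P,a)$, where $P$ is a continuum on which $T_n\phi\ge a$, converge in law jointly with $\phi$. By Skorokhod's theorem we may take the convergence to be almost sure. A continuum in the open domain is called {\bf $a$-high} if it is a limit of continua on which $T_n\phi\ge a-o(1)$. We define {\bf $a$-low} continua in the same way. These notions are unaffected by $o(1)$ changes of $T_n\phi$. An assertion that holds in every subsequential limit is an assertion about convergence in probability. It therefore survives absolutely continuous changes of the law of $\phi$, and it may be applied conditionally in a random subdomain.

\subsection{Decoupling}

\begin{lemma}\label{l.dec}
Consider a Gaussian field with Cameron--Martin space $\mathcal H$, and spaces $\mathcal L_k$ of linear functionals of the field. Suppose that to each $f\in\mathcal H$ one can associate $f_k\in\mathcal H$ such that $L(f_k)=L(f)$ for all $L\in\mathcal L_k$, and $\sum_k\|f_k\|^2\le p\|f\|^2$. If $E_k\in\sigma(\mathcal L_k)$, then $\P[\bigcap_kE_k]\le\prod_k\P[E_k]^{1/p}$.
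\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $\Var(\sum L_k)\le p\sum\Var(L_k)$ for $L_k\in\mathcal L_k$. This is the hypothesis of the Gaussian H\"older inequality \cite[Theorem 1]{CDP}, which states that $\E\prod F_k\le\prod\|F_k\|_p$ for nonnegative $\sigma(\mathcal L_k)$-measurable $F_k$.
\end{proof}

We will always obtain $f_k$ by multiplying by a cutoff. The Poincar\'e and Hardy inequalities give a bounded $p$ in the following cases:
\begin{itemize}
\item blocks of a strip, where moreover $p\le1+C/\ell$ if the blocks are at distance at least $\ell$ from one another;
\item hyperbolic discs of a fixed radius with bounded overlap;
\item Euclidean discs of a common radius with bounded overlap, if the functionals ignore additive constants. Here one subtracts the local mean of $f$ before multiplying. If $\mathcal H=V_n$ and the radius is at least $C\eps_n$, one also interpolates the product.
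\end{itemize}

\subsection{First passage sets and metric graphs}

A {\bf $b$-hole} of a field $\phi$ is a simply connected domain $O'$, determined by $\phi$, such that given $O'$ the field in $O'$ is a GFF with constant boundary value $b$. The metric graph GFF is the discrete GFF with independent Brownian bridges added along the edges \cite{Lu}. We use the following results.

\begin{enumerate}
\item[(F1)] Let $\phi$ be a GFF in a simply connected domain, with piecewise constant boundary data $u>b$. The {\bf first passage set} $A_b$ is a local set determined by $\phi$ and connected to the boundary. It grows as $b$ decreases, the components of its complement are $b$-holes, and the conditional mean of $\phi-b$ is a nonnegative measure \cite{ALS1}.

\item[(F2)] On a metric graph with boundary data $u\ge0$, superpose a critical loop soup and a Poisson process of boundary excursions, with intensity $\frac12u(x)u(y)$ times the excursion measure from $x$ to $y$. The union of the clusters that contain excursions has the law of the set joined to the boundary by paths on which the GFF is positive. In the continuum the same construction, with $u-b$ in place of $u$, yields $A_b$ after taking the closure \cite{ALS2}.

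\item[(F3)] Suppose that a metric graph GFF has boundary value $t>0$ on two disjoint sets and zero elsewhere. The two sets are joined by a positive path with probability $1-\exp(-2t^2\mathcal C)$, where $\mathcal C$ is the mass of the excursions from the first to the second \cite[Section 3]{LW}.

\item[(F4)] A zero boundary GFF $g$ in a bounded simply connected domain $O$ determines a family of disjoint signed continua in $O$, its {\bf clusters}. Only finitely many exceed any given diameter. The outer boundary of a negative cluster is a nested $\CLE$ loop with inner boundary value $-2\lambda$. The complementary components surrounded by a cluster are $0$-holes. The holes of $A_{-2\lambda}$ are the interiors of the outermost nested $\CLE$ loops with inner value $-2\lambda$. If metric graph GFFs on square grid approximations of $O$ converge to $g$, then their sign clusters, ordered by diameter, converge in probability to those of $g$, with their signs \cite[Theorems 1--3 and Section 3]{ALS3}.

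\item[(F5)] For a zero boundary GFF, every neighborhood of a given boundary point almost surely contains a hole of $A_{-\lambda}$ whose closure meets the boundary. Indeed, the loops labelled $-\lambda$ of the two-valued set with levels $\pm\lambda$ bound such holes \cite{ASW,AS}, and scale invariance in the half plane places one in each neighborhood.
\end{enumerate}

\begin{lemma}\label{l.hit}
In \textup{(F1)}, let $z$ be at distance $d$ from the boundary. Then $A_b$ meets $B(z,d/4)$ with probability at most $C(u(z)-b)$.
\end{lemma}

\begin{proof}
Let $X$ be a smooth radial average of $\phi-b$ over $B(z,d/2)$. Given the local set, $X$ is Gaussian with mean $Y\ge0$ and variance $\Var X-\tau$. On the event in question, $\tau\ge c$. Computing $\E e^{-X}$ in two ways gives $e^{-(u(z)-b)}=\E e^{-Y-\tau/2}\le\E e^{-\tau/2}$.
\end{proof}

We also need a local version of the metric graph field. Add diagonals to the grid $2^{-n}\Z^2$, so that projection produces the usual discrete GFF with unit conductances. Localize the projection as in Section \ref{ss.local}, restrict it to the horizontal and vertical edges, and add independent Brownian bridges. Call the result $\widetilde T_n\phi$. It is local, and $\widetilde T_n(\phi+f)-\widetilde T_n\phi\to f$ for smooth $f$. Let $g$ be a zero boundary GFF in a bounded domain. By \eqref{e.SW}, $\widetilde T_ng$ is within $o(1)$, on compact sets, of the metric graph GFF $\tilde g_n$ obtained by projecting $g$ in that domain.

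\section{Fine scale preliminaries}

In this section we work in the coordinates of $D_n$, and we write $\eps=\eps_n$ and $\varphi=S_nh^0$. Constants may depend on $\kappa$ or $\rho$.

\subsection{Averages against harmonic measure}

Let $K$ be a continuum with $B(0,1)\subset K\subset B(0,7/2)$. Let $v=v_K$ be the continuous function that is zero on $K$, one outside $B(0,5)$, and harmonic elsewhere. Let $\omega=\omega_K$ be the measure $\Delta v$ on $B(0,5)$. Its total mass lies between two positive constants, and
\begin{equation}\label{e.doubling}
\omega(B(x,s))\le C(s/t)^{1/2}\omega(B(x,t)),\qquad v(x)\le C\omega\bigl(B(x,C\dist(x,K))\bigr)
\end{equation}
for $0<s\le t\le1$.

To see this, take $x\in K$ and let $M(s)$ be the maximum of $v$ on $B(x,s)$. Beurling's estimate gives $M(s)\le C(s/t)^{1/2}M(t)$, and Jensen's formula gives $\omega(B(x,s))\le CM(2s)$. In $B(x,4s)$, the Green potential of $\omega$ agrees on $K$ with the least harmonic majorant of $v$. By Harnack's inequality it is therefore at least $cM(s)$ on $K\cap B(x,2s)$. That set carries a probability measure with bounded Green potential, since it meets every circle about $x$ of radius less than $2s$. Integrating gives $M(s)\le C\omega(B(x,4s))$, and \eqref{e.doubling} follows.

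The next lemma says that harmonic measure cannot concentrate on the places where a weakly dependent field is large, however $K$ is chosen.

\begin{lemma}\label{l.greedy}
Let $X_q\ge0$ be indexed by the squares of a grid of side $\ell\le1$. Suppose that $\P[X_q>t]\le Ce^{-ct^2}$, and that subfamilies at distance greater than $C\ell$ are independent. Then, uniformly in $\ell$,
\[
\E\sup_K\sum_q\omega_K\bigl(B(x_q,C\ell)\bigr)X_q\le C',
\]
where $x_q$ is the center of $q$.
\end{lemma}

\begin{proof}
After replacing $X_q$ by a maximum over nearby squares, we may use the weights $\omega_K(q)$. Fix a large $t$ and put $p=Ce^{-ct^2}$. Define
\[
p_j=p^{(3/2)^j},\qquad R_j=\lfloor p_j^{-1/10}\rfloor,\qquad\ell_0=\ell,\qquad\ell_{j+1}=R_j\ell_j ,
\]
and use nested grids of sides $\ell_j$. A square $q$ of level $0$ is bad if $X_q>t$. A square of level $j+1$ is bad if it contains two bad squares of level $j$ at distance greater than $C\ell_j$. Since $R_j^4p_j^2\le p_{j+1}$, a square of level $j$ is bad with probability at most $p_j$.

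Let $J$ be the first index with $\ell_{J+1}>1$, and let $j<J$. Within a good square of level $j+1$, the bad squares of level $j$ lie in one disc of radius $C\ell_j$. By \eqref{e.doubling}, the total mass of these discs is at most $CR_j^{-1/2}$, for every $K$. The expected number of bad squares of level $J$ that meet $B(0,5)$ is at most $CR_J^2p_J$. Each bad square of level $0$ lies either in one of the discs or in a bad square of level $J$. Hence
\[
\E\sup_K\sum_q\omega_K(q)1_{X_q>t}\le C\sum_jR_j^{-1/2}+CR_J^2p_J\le Cp^{1/20}.
\]
Now integrate over $t$.
\end{proof}

\subsection{Tightness of crossing heights}

Let $\bar\varphi_{x,r}$ be the average of $\varphi$ against a fixed smooth radial density, scaled to have support in $B(x,r/2)$.

\begin{proposition}\label{p.cross}
Suppose that $r\ge C\eps$ and $B(x,10r)\subset D_n$. The probability that the set $\{|\varphi-\bar\varphi_{x,r}|\ge T\}$ contains a continuum joining $\partial B(x,r)$ to $\partial B(x,3r)$ is at most $C/T$.
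\end{proposition}

\begin{proof}
By scaling and symmetry, take $x=0$ and $r=1$, and consider the set $\{\varphi-\bar\varphi\ge T\}$. Let $K_0$ be the union of $\overline{B(0,1)}$ and of the components of $\{\varphi-\bar\varphi\ge T\}\cap\overline{B(0,3)}$ that meet it. Let $K'$ be the union of the closed squares of $\eps\Z^2$ that meet $K_0$. The event $\{K'=k\}$ is determined by $\varphi|_k$. Let $K$ be the union of the squares within distance $4\eps$ of $K'$.

Fix a smooth cutoff $\chi$, supported in $\{3/2<|z|<9/2\}$ and equal to one on $\{2\le|z|\le4\}$. With $v=v_K$ and $f=\chi v$, integration by parts gives
\[
\int(\varphi-\bar\varphi)\chi\,d\omega=-(\varphi,f)_\nabla-\int(\varphi-\bar\varphi)\,(2\nabla\chi\cdot\nabla v+v\Delta\chi).
\]
Let $X_q$ be the oscillation of $\varphi$ on the $C\eps$-neighborhood of the square $q$. The left side is at least $T\int\chi\,d\omega-\sum_q\omega(q)X_q$. When there is a crossing, $\int\chi\,d\omega\ge c$. It is therefore enough to bound the expectations of the following three terms.

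\smallskip\noindent{\it The oscillations.} We may realize $\nabla h^0$ as the orthogonal projection of a vector white noise $W$ onto gradients. For projections, $(\nabla\varphi,V)=\E[W(V)\mid\varphi]$ for $V\in L^2$. For mollifications, $\nabla\varphi$ is the conditional expectation of the mollification of $W$. Now $X_q\le C\eps\sup|\nabla\varphi|$, the supremum being over a neighborhood of $q$. By Jensen's inequality, in bounding $\E\sup_K\sum\omega_K(q)X_q$ we may replace $\nabla\varphi$ by the triangle averages of $W$, or by its mollification. Lemma \ref{l.greedy} then gives a bound $C$.

\smallskip\noindent{\it The cutoff term.} Use a partition of unity subordinate to the Whitney squares $Q$ of the complement of $K$. Let $Y_\ell$ be the supremum of $|(\varphi-\bar\varphi,\zeta)|$ over functions $\zeta$ supported in a disc of radius $\ell$ in $B(0,5)$ and satisfying $|\nabla^k\zeta|\le\ell^{-2-k}$ for $k\le2$. We have $\E Y_\ell\le C\ell^{-1/2}$. Indeed, this is the usual H\"older regularity of the GFF, and it passes to $\varphi$ by Jensen's inequality. By \eqref{e.doubling} and derivative estimates for harmonic functions, a square $Q$ of side $\ell$ contributes at most $C\ell\,\omega(B(x_Q,C\ell))Y_{C\ell}$. The squares of side $\ell$ thus contribute at most $C\ell^{1/2}$ in expectation, and this is summable over dyadic $\ell$.

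\smallskip\noindent{\it The term $(\varphi,f)_\nabla$.} Fix the value $k$ of $K'$, so that $f$ is deterministic. For mollifications, $(\varphi,f)_\nabla$ is uncorrelated with $\varphi|_k$, because $f$ vanishes within distance $2\eps$ of $k$. So its expectation on $\{K'=k\}$ is zero. For projections the same holds for $(\varphi,If)_\nabla$, where $I$ is nodal interpolation. It remains to bound
\[
(\varphi,f-If)_\nabla=\sum_\tau\nabla\varphi|_\tau\cdot\int_\tau\nabla(f-If),
\]
the sum being over triangles. If $\tau$ is within distance $C\eps$ of $K$, then the divergence theorem bounds the integral by $C\eps\sup_\tau v$. By \eqref{e.doubling}, these triangles are handled exactly as the oscillations were.

Group the other triangles according to the dyadic Whitney square $Q$ that contains their barycenter. We choose the squares to have side $\ell\in[\eps,1/100]$ and distance at least $100\ell$ from $K$. Near $Q$, expand $v$ in the real and imaginary parts $p_j$ of $((z-x_Q)/2\ell)^j$. The coefficients are at most $C10^{-j}v(x_Q)$. On the triangles assigned to $Q$, the field $V_{Q,j}=\nabla(\chi p_j-I(\chi p_j))$ has $L^2$ norm at most $C(1+j)^2\eps/\ell$. So these triangles contribute at most
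\[
C\,\frac\eps\ell\;\omega(B(x_Q,C\ell))\sum_j10^{-j}\,\frac\ell\eps\,|(\nabla\varphi,V_{Q,j})| .
\]
The last sum does not involve $K$. Replace $\nabla\varphi$ by $W$ and apply Lemma \ref{l.greedy} at scale $\ell$. The squares of side $\ell$ contribute at most $C\eps/\ell$, which is summable over dyadic $\ell\ge\eps$.
\end{proof}

\begin{corollary}\label{c.tight}
Let $\mathcal K\subset\U$ be compact and let $s,\theta>0$. There is a $T$ with the following property. If $\Phi:\U\to O\subset\U$ is conformal and $g$ is a zero boundary GFF in $O$, then the $\limsup$ of the probability that $|T_ng|\circ\Phi\ge T$ on some continuum in $\mathcal K$ of diameter at least $s$ is at most $\theta$.
\end{corollary}

\begin{proof}
Apply Koebe's theorem to $\psi_n\circ\Phi$. The continuum must cross one of a bounded number of annuli, each with radius comparable to, and much smaller than, its distance from the boundary of $\psi_n(O)$. Write $h^0=g+H$. On an annulus with center $x$, the function $T_ng$ equals $\varphi-\bar\varphi$, plus the local average of $g$, minus $H-H(x)$, plus $o(1)$. The second and third terms are tight, uniformly in $O$ and $\Phi$. Proposition \ref{p.cross} handles the first.
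\end{proof}

\subsection{Contour lines do not run side by side}

Pass to a subsequence along which $\psi_n\to\psi$. We consider small axis-parallel rectangles $R$ in a fixed compact subset of $\psi(\U)$. Constants may depend on this compact set and on a bound for $|u_n|$ near it. Let $\mathcal N(R)$ be the number of contour arcs that cross $R$ from left to right. A {\bf gap} is the region between two consecutive such arcs. Let $\mathcal M(R,\alpha)$ be the number of gaps of area at most $\alpha$.

\begin{lemma}\label{l.russo}
Let $R$ have width $w$, and let $R'$ be its left third. For $k,K\ge1$,
\[
\P[\mathcal M(R,\alpha)\ge k]\le\P[\mathcal N(R')>K]+Cw^{-4}(\alpha+\eps)(1+K/k).
\]
\end{lemma}

\begin{proof}
Let $r=C_1(\alpha/w+\eps)$, with $C_1$ large. We may assume $r\le w/200$, since otherwise the bound is trivial. Consider the squares $q$ of $r\Z^2$ that meet the portion of $R$ between one half and five sixths of its width. Choose a Cameron--Martin function $b_q$ (in $V_n$, for projections) with $\|b_q\|_\nabla$ of order one, such that $b_q$ and $S_nb_q$ are supported in $B(x_q,10r)$, $0\le S_nb_q\le1$, and $S_nb_q=1$ on $B(x_q,6r)$. Put $Z_q=(h^0,b_q)_\nabla/\|b_q\|_\nabla^2$.

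Call $q$ good if $|Z_q|\le T$ and the crossing of Proposition \ref{p.cross}, with center $x_q$ and radius $2r$, does not occur. If $T$ is a large constant, then Lemma \ref{l.dec} and a union bound show the following, outside an event of probability $Cr^{-2}e^{-cw/r}$. On every self-avoiding path of $n_0=\lfloor w/4r\rfloor$ touching squares, at least half of the squares are good.

Consider a gap of area at most $\alpha$. The points of the gap that are equidistant from its two bounding arcs contain a continuum joining the left and right sides. This continuum meets each square of some path of $n_0$ squares. Let $x$ be a point of the continuum in such a square $q$. Either $B(x,r)$ lies in the gap, or both arcs meet $B(x,r)$. The first alternative holds for at most $C\alpha/r^2\le n_0/4$ squares. So there are at least $n_0/4$ good squares for which the second holds. Call these the cuts of the gap.

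By symmetry we need only count gaps in which $h_n$ is negative just above the lower arc. Such a gap contains a negative crossing of $R$, and hence a component $F$ of $\{h_n<0\}\cap R'$ that crosses $R'$. Different gaps give different components, and there are at most $\mathcal N(R')+1$ components. Let $E_F$ be the event that $F$ is joined to the right side of $R$ within $\{h_n<0\}\cap R$.

Let $q$ be a cut. A zero contour crosses the annulus around $q$, so $|\bar\varphi_{x_q,2r}|\le T+C$. The annulus therefore contains a circuit on which $|h_n|\le2T+C$. This circuit surrounds a path across the gap from one bounding arc to the other. Increasing $Z_q$ by a suitable constant makes the circuit positive, creates no new negative points, and so destroys $E_F$. Thus the threshold value of $Z_q$ for $E_F$, given all the other coordinates of the field, lies in a fixed bounded interval.

Divide the squares into a bounded number of classes in which the discs $B(x_q,10r)$ are disjoint, and fix a class. Condition on $h_n|_{R'}$, and fix $F$. The $Z_q$ are independent Gaussians, independent of the conditioning, and $E_F$ is decreasing in each. Shifting them one at a time, as in the proof of Russo's formula, gives
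\[
\liminf_{t\downarrow0}\frac{\P[h^0\in E_F]-\P[h^0+t\sum b_q\in E_F]}t\ge c\sum_q\P[q\text{ is a cut of the gap of }F].
\]
On the other hand, there is an $f$ with $S_nf\ge\sum S_nb_q$, with $S_nf=0$ on $R'$, and with $\|f\|_\nabla\le C/w$. By monotonicity and the Cameron--Martin theorem, the left side is at most $C/w$.

Sum over the classes and over $F$. On $\{\mathcal N(R')\le K\}$, the expected total number of cuts is at most $CK/w$. Markov's inequality gives
\[
\P[\mathcal M(R,\alpha)\ge k]\le\P[\mathcal N(R')>K]+\frac{CKr}{kw^2}+Cr^{-2}e^{-cw/r},
\]
and the last term is at most $Cr/w^3$.
\end{proof}

\begin{proposition}\label{p.thin}
For each fixed $R$, we have $\lim_{\alpha\to0}\limsup_n\P[\mathcal M(R,\alpha)\ge1]=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{l.russo}, it suffices to prove that $\mathcal N(R)$ is tight for every $R$. Let $R_0=R$ and $R_{j+1}=R_j'$. Starting from a large integer $k_0$, put $k_{j+1}=k_j\lceil\min(k_j,1/\eps)^{1/2}\rceil$. If $\mathcal N(R_j)>2k_j$, then at least $k_j$ gaps have area at most $1/k_j$. So
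\[
\P[\mathcal N(R_j)>2k_j]\le\P[\mathcal N(R_{j+1})>2k_{j+1}]+C_R\,81^j\min(k_j,1/\eps)^{-1/2}.
\]
Stop at the first $j$ with $k_j\ge\eps^{-2}$. This takes $O(\log\log(1/\eps))$ steps. Each $\mathcal N(R_j)$ is at most the number of zeros of $h_n$ on the left side of $R$. That number has mean at most $C/\eps$, trivially for projections and by Rice's formula for mollifications. Thus the final probability is at most $C\eps$. The sum of the errors tends to zero as $n\to\infty$ and then $k_0\to\infty$.
\end{proof}

\section{The height gap}\label{s.gap}

The purpose of this section is to prove the following substitute for the height gap lemma.

\begin{theorem}\label{t.gap}
Let $O'$ be a $b$-hole, and let $a\ge b+\lambda$. Almost surely, every $a$-high continuum that meets $O'$ is contained in $O'$. The same holds for $a$-low continua when $a\le b-\lambda$.
\end{theorem}

\subsection{The critical height}

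We say that $m$ is {\bf admissible} if the following holds for every conformal map $\Phi:\U\to O\subset\U$ and every $r_0<1$. If $g$ is a zero boundary GFF in $O$, then
\[
\lim_{r\uparrow1}\limsup_n\P\bigl[\{T_ng\circ\Phi\ge m\}\text{ joins }B(0,r_0)\text{ to }\partial B(0,r)\text{ in }\overline{B(0,r)}\bigr]=0 .
\]
Let $m_*$ be the infimum of the admissible numbers.

\begin{lemma}
We have $m_*<\infty$.
\end{lemma}

\begin{proof}
Take a maximal $1$-separated set of points $z_i$ for the hyperbolic metric. Let $E_i$ be the event that $T_ng\circ\Phi\ge m$ on a continuum of hyperbolic diameter at least one, within distance three of $z_i$. By Corollary \ref{c.tight} and M\"obius invariance, $\limsup_n\P[E_i]\le\theta(m)$, where $\theta(m)\to0$. A connection from $B(0,r_0)$ to $\partial B(0,r)$ produces a self-avoiding path of $\ell$ points in a graph of bounded degree, on which all the $E_i$ occur. Here $\ell\to\infty$ as $r\uparrow1$. By Lemma \ref{l.dec}, its probability is asymptotically at most $C(r_0)(C\theta(m)^{1/p})^\ell$.
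\end{proof}

\begin{lemma}\label{l.dom}
Let $O'$ be a $b$-hole. If $a-b>m_*$, then every $a$-high continuum that meets $O'$ lies in $O'$. If $O'$ is bounded and $a>b$, the same holds for the $a$-high continua defined using $\widetilde T_n$.
\end{lemma}

\begin{proof}
A continuum that meets $O'$ and leaves it joins some compact subset of $O'$ to the complement of every larger one. Condition on $O'$ and use the locality of $T_n$. The first claim then follows from the admissibility of a number between $m_*$ and $a-b$. For the second, the approximating continua lie in positive sign clusters of the zero boundary metric graph field in $O'$. By (F4), the macroscopic ones converge to compact subsets of $O'$.
\end{proof}

From now until the end of Section \ref{ss.improve}, we assume that $m_*>\lambda$. Fix $m_1$ and $\eta\in(0,\lambda/4)$ with
\[
\lambda<m_1,\qquad m_1+3\eta<m_* ,
\]
and consider levels $a\in[m_*-\eta,m_*]$.

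We work in the strip $\St=\R\times(0,\pi)$. The {\bf depth} of a point is its distance from $\partial\St$. Fix a conformal map from $\St$ onto some $O\subset\U$. We write $g$ for the zero boundary GFF in $\St$, and $T_ng$ for the pullback of its approximation in $O$. The grid that defines $\widetilde T_n$ is drawn in $\St$ itself. We only consider continua of depth at least $s_*$, where $s_*>0$ is fixed and arbitrarily small. {\it All constants below are independent of $O$, of the conformal map, of $a$ and of $s_*$, and probability bounds refer to the $\limsup$ in $n$.} A {\bf slab} is a set $[x,x+1]\times(0,\pi)$, and it is always crossed from left to right.

\begin{lemma}\label{l.hug}
For each $\theta>0$ there is an $s>0$ such that, with probability at least $1-\theta$, every continuum that crosses a given slab and on which $T_ng\ge a-\eta$ reaches depth greater than $2s$ in that slab.
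\end{lemma}

\begin{proof}
By (F5), the slab contains a hole of $A_{-\lambda}$ touching the upper boundary, and another touching the lower boundary. For small $s$, both reach depth greater than $2s$ with probability at least $1-\theta$. A crossing at depth at most $2s$ would meet one of them and leave it. Since $a-\eta+\lambda>m_*$, Lemma \ref{l.dom} forbids this.
\end{proof}

A {\bf chain} is a finite connected union of continua, each of which is either $a$-high for $T_n$ or $0$-high for $\widetilde T_n$.

\begin{lemma}\label{l.chain}
Let $a=m_*-\delta$, where $0<\delta\le\eta$. Let $W\ge1$, $s>0$ and $1\le x\le x'$. The probability that some chain crosses the slab $[-1,0]\times(0,\pi)$ and meets $[x,x']\times[s,\pi-s]$ is at most
\[
e^{-cW^2}+C(s)\,\bigl(x'\delta+We^{-x}\bigr).
\]
\end{lemma}

\begin{proof}
Add to $g$ the bounded harmonic function with boundary value $W$ on the negative half of $\partial\St$ and zero on the positive half. A chain for $g$ is a chain for the new field. Let $A$ be the first passage set of the new field at level $-2\delta$.

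By (F2), $A$ contains top-to-bottom crossings of the strip arbitrarily far in both directions, so its holes are bounded. Also by (F2), $A$ contains such a crossing in the given slab, except with probability $e^{-cW^2}$. Lemma \ref{l.dom} applies to both kinds of continua in a chain, since $a+2\delta>m_*$ and $2\delta>0$. So a chain that meets $A$ is contained in $A$. Finally, apply Lemma \ref{l.hit} to a net of points $z$ in $[x,x']\times[s,\pi-s]$. At such a point, the mean of the new field is at most $CWe^{-\operatorname{Re}z}$.
\end{proof}

\subsection{An obstacle}

The next lemma is the only place where the value of $\lambda$ is used quantitatively. Let $Q\subset\St$ be a dyadic square, with coordinates in which $Q=[-1,1]^2$. Let $w$ be the bounded harmonic function in $Q$ with value $2m_1$ on the vertical sides and zero on the horizontal sides. For a small dyadic number $\sigma$, say that $Q$ is {\bf horizontally successful} if
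\begin{itemize}
\item $\widetilde T_ng^Q+w\ge-\eta/4$ on a horizontal crossing of $[-1+\sigma,1-\sigma]\times[-1+5\sigma,1-5\sigma]$, which we call the {\bf bridge}, and
\item $T_ng^Q+w\le m_1$ on a vertical crossing of $[-1+3\sigma,1-3\sigma]^2$, which we call the {\bf barrier}.
\end{itemize}
Vertical success is defined by exchanging the coordinates, which replaces $w$ by $2m_1-w$.

\begin{lemma}\label{l.pattern}
There are $\sigma,c_0>0$, depending only on $m_1$, such that for large $n$ the square $Q$ is successful in one of the two directions with probability at least $c_0$.
\end{lemma}

\begin{proof}
Consider the metric graph GFF in $Q$ with the boundary values of $w$. In (F2), retain only the loops and excursions that stay in $[-1,1]\times(-1+5\sigma,1-5\sigma)$. By (F3), this rectangle has a positive horizontal crossing with probability at least $1-\exp(-8m_1^2\mathcal C)$, where $\mathcal C$ is the mass of its left-to-right excursions.

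As $n\to\infty$ and $\sigma\to0$, $\mathcal C$ tends to the corresponding Brownian mass for a square. Mapping to the half plane and integrating the kernel $1/(\pi(x-y)^2)$ shows that this mass is $\pi^{-1}\log2$. The lower bound thus tends to
\[
1-2^{-8m_1^2/\pi}=1-2^{-m_1^2/\lambda^2}>\tfrac12 .
\]
So for suitable $\sigma$ and $c_0$, a bridge in either specified direction exists with probability at least $\frac12+c_0$.

By planar duality, the inner square is either crossed vertically by $\{T_ng^Q+w\le m_1\}$ or crossed horizontally by $\{T_ng^Q+w\ge m_1\}$. One of these events has probability at least $\frac12$. If it is the first, horizontal success has probability at least $c_0$. If it is the second, use the symmetry $g^Q\mapsto-g^Q$. It shows that $\{T_ng^Q+2m_1-w\le m_1\}$ crosses horizontally with probability at least $\frac12$, and so vertical success has probability at least $c_0$.
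\end{proof}

A {\bf block} is a translate of $[0,7]\times(0,\pi)$. Its left, middle and right slabs lie over $[1,2]$, $[3,4]$ and $[5,6]$. We next show that a shift of the field can usually stop all high paths in a block, while letting chains through.

\begin{lemma}\label{l.block}
For each $\theta>0$ there are a constant $L$ and a finite list of smooth functions, compactly supported in the block and nonnegative outside $(2,5)\times(0,\pi)$, with the following property. With probability at least $1-\theta$, some $f$ in the list satisfies:
\begin{enumerate}
\item[(a)] The set $\{T_n(g+f)\ge a\}$ does not cross the middle slab.
\item[(b)] The block contains two continua on which $T_n(g+f)\ge a$, joined by a continuum on which $\widetilde T_n(g+f)\ge0$. The first meets every crossing of the left slab by $\{T_ng\ge a\}$, and the second meets every such crossing of the right slab.
\item[(c)] $|(g,f)_\nabla|+\|f\|_\nabla^2\le L$.
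\end{enumerate}
\end{lemma}

\begin{proof}
Each of the following choices discards an event of probability at most $\theta/5$. First choose a small $s$ so that the conclusion of Lemma \ref{l.hug} holds in all three slabs. Next place many disjoint dyadic squares in the middle slab, at depth at least one. The fields $g^Q$ in these squares are independent, so by Lemma \ref{l.pattern} one of them is successful. Call it $Q$, and let $w$ be the harmonic function for its direction of success. The harmonic part $g_Q$ has a fixed law. So we can choose $f_0\in C_c^\infty(Q)$, from a fixed finite list, with
\[
|g_Q+f_0-w-\eta|\le\eta/4\quad\text{on }[-1+\sigma,1-\sigma]^2 .
\]
For large $n$, we then have $\widetilde T_n(g+f_0)\ge\eta/3$ on the bridge, and $T_n(g+f_0)\le m_1+3\eta/2\le a-\eta/2$ on the barrier.

For each square and each direction, fix a corridor that crosses the middle slab at depth at least $1/2$. It should meet $Q$ exactly in the band of half-width $1-4\sigma$ parallel to the bridge. (In the vertical case the corridor bends on either side of $Q$.) Choose smooth compactly supported functions $\chi^\pm\ge0$ with disjoint supports, as follows.
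\begin{itemize}
\item $\chi^-$ is supported in $(2,5)\times(0,\pi)$. It equals one at the points of the middle slab that have depth at least $s$ and lie outside the corridor. It vanishes on a slightly narrower corridor, which contains the rectangle of the bridge.
\item $\chi^+$ equals one on two connected open sets. The first contains $[1,2]\times[s,\pi-s]$ and the portion of length $\sigma$ at one end of the rectangle of the bridge. The second contains $[5,6]\times[s,\pi-s]$ and the portion at the other end. Within the middle slab, $\chi^+$ is supported in the corridor, and it vanishes on the square of the barrier.
\end{itemize}
Let $s'$ be very small compared with all these shapes. By Corollary \ref{c.tight}, we can choose $T$ so that every continuum in the supports of $\chi^\pm$ on which $|T_ng|\ge T$ has diameter less than $s'$. Put
\[
f=f_0+T'(\chi^+-\chi^-),\qquad T'=T+m_*+\max|f_0|+1 .
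\]

A crossing of the middle slab by $\{T_n(g+f)\ge a\}$ cannot penetrate $\{\chi^-=1\}$ by more than $s'$. It therefore stays either at depth less than $2s$, or within $s'$ of the corridor. The first case is excluded by the choice of $s$, since $f\le0$ there. In the second case it must meet the barrier, on which $f\le f_0$, and this is impossible. This proves (a).

In each of the two open sets where $\chi^+=1$, the set $\{T_n(g+f)\le a\}$ contains no continuum of diameter $s'$. By duality, $\{T_n(g+f)>a\}$ crosses lengthwise every rectangle in a fine network of overlapping rectangles. The union of these crossings is a continuum. It meets the corresponding end of the bridge, and it meets every crossing of the corresponding slab that reaches depth $2s$. Since $f\ge f_0$ on the bridge, (b) follows. Finally, the list of possible $f$ is finite, so (c) holds for large $L$.
\end{proof}

Call a block {\bf good} if some $f$ in the list satisfies (a), (b) and (c). This event depends only on the field and the Brownian bridges in or near the block.

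\subsection{Lowering the critical height}\label{ss.improve}

\begin{proposition}\label{p.lower}
We have $m_*\le\lambda$.
\end{proposition}

\begin{proof}
We continue to assume the contrary. Let $N$ be a large multiple of four, put $\delta=e^{-8N}$ and $a=m_*-\delta$, and let $X$ be the event that $\{T_ng\ge a\}$ crosses $[-1,7N]\times[s_*,\pi-s_*]$ horizontally. We claim that for some $c_1>0$ and all large $N$,
\begin{equation}\label{e.arm}
\P[X]\le e^{-(7+c_1)N}.
\end{equation}

Divide $[0,7N]\times(0,\pi)$ into $N$ blocks. By Lemma \ref{l.dec}, we can choose $\theta$ in Lemma \ref{l.block} so that at least $N/4$ of the first $N/2$ blocks are good, except with probability $e^{-20N}$. Let $J$ be the length of the list, and put
\[
\Lambda=Je^L,\qquad\beta=\frac1{4e\Lambda},\qquad b=\lfloor\beta N\rfloor .
\]
By Lemmas \ref{l.hug} and \ref{l.dec}, there is an $s_2>0$ such that, except with probability $e^{-20N}$, every crossing in the definition of $X$ reaches depth $s_2$ in one of the last $\lceil\beta N/14\rceil$ blocks. We take this to hold for every crossing of those blocks, as Lemma \ref{l.hug} allows. Let $X'$ be $X$ with the two exceptional events removed.

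On $X'$, choose any set $I$ of $b$ good blocks among the first $N/2$. In each of them add to $g$ the first function in the list that satisfies (a)--(c). The new field has two properties.

First, it determines $I$. Indeed, $I$ is exactly the set of blocks whose middle slab is not crossed at level $a$, by (a) and locality.

Second, it has a chain from $\{x=-1\}$ to a point of depth $s_2$ in the last $\lceil\beta N/14\rceil$ blocks, in the sense that a union of at most $4N$ continua satisfies the defining inequalities up to $o(1)$. To see this, consider two consecutive blocks of $I$. The original crossing has a subcontinuum running from the left side of the right slab of the first block to the right side of the left slab of the second, and staying between these two lines. The shift is nonnegative there. The same holds before the first block of $I$ and after the last. By (b), these pieces are linked through the blocks of $I$. Let $Y$ denote the event that such a union exists.

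By (c) and the Cameron--Martin theorem, for a fixed $I$ and a fixed choice of functions, the probability of the original event is at most $e^{Lb}$ times that of its image. There are $J^b$ choices of functions, and images with different $I$ are disjoint. Therefore
\[
\binom{N/4}b\,\P[X']\le\Lambda^b\,\P[Y].
\]
The binomial coefficient is at least $(e\Lambda)^b$, so $\P[X']\le e^{-b}\P[Y]$. Lemma \ref{l.chain}, with $W=N$, gives $\P[Y]\le CNe^{-7N+\beta N/2}$. This proves \eqref{e.arm} with $c_1=\beta/3$.

Now fix a large $N$, and with it $\delta$ and $a$. A crossing of a long rectangle of length $x$ contains crossings of translates of the rectangle in \eqref{e.arm}, separated by gaps of length $\sqrt N$. Lemma \ref{l.dec} applies with $p=1+C/\sqrt N$. If $N$ was chosen large enough, the probability of the long crossing is at most $C(N)e^{-(1+c_2)x}$ for some $c_2>0$. This bound is uniform in $O$, in the conformal map and in $s_*$.

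Finally, consider the connection in the definition of admissibility, at level $a$. It ends within distance $2(1-r)$ of one of $O(1/(1-r))$ fixed points $\xi$ on the unit circle. Map the disc to $\St$, sending $\mp\xi$ to $\mp\infty$ and $0$ to $i\pi/2$. The connection then crosses a rectangle of length $\log(1/(1-r))-C(r_0)$. Its probability is thus at most a constant times $(1-r)^{c_2}$. So $a=m_*-\delta$ is admissible, contradicting the definition of $m_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.gap}]
For rational $t>0$, consider the first passage set at level $b-t$ of the field in $O'$. By Proposition \ref{p.lower}, Lemma \ref{l.dom} applies to its holes. By Lemma \ref{l.hit} and monotonicity, every point of $O'$ lies in one of these holes once $t$ is small. So an $a$-high continuum that meets $O'$ meets a hole and is contained in it. The statement about low continua follows by changing signs.
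\end{proof}

\section{Proofs of main results}

We first locate the low continua that do not approach the boundary.

\begin{lemma}\label{l.low}
Let $g$ be a zero boundary GFF in a simply connected $O\subset\U$. Almost surely, each $(-\lambda)$-low continuum $Z$ that is not a point lies in the closure of a single hole of $A_{-2\lambda}$.
\end{lemma}

\begin{proof}
By (F4), it is enough to show that $Z$ lies in one negative cluster. A continuum is not a countable disjoint union of two or more nonempty closed sets, by Sierpi\'nski's theorem. So it is enough to show that each $z\in Z$ lies in some negative cluster.

From a fixed countable family, choose a round annulus in $O$ that surrounds $z$ and is crossed by $Z$. Let $\chi\ge0$ be smooth, supported in the annulus, and equal to one on a smaller concentric annulus. For an integer $T$, the field $g-T\chi$ has a law equivalent to that of $g$, and $Z$ is also $(-\lambda)$-low for it.

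Let $\tilde g_n$ be the metric graph approximation of $g$, and let $\chi_n$ be the interpolant of $\chi$. Since $\chi_n\to\chi$ in $H^1_0$, (F4) and the Cameron--Martin theorem show that the sign clusters of $\tilde g_n-T\chi_n$ converge to the clusters of $g-T\chi$. Apply (F2) to $T-\tilde g_n$. Except with probability $e^{-cT^2}$, some excursion makes a circuit in the smaller annulus, and $\tilde g_n-T\chi_n$ is negative on that circuit. Hence for some $T$ the field $g-T\chi$ has a negative cluster $F$ that is the limit of metric clusters containing such circuits.

If $z\notin F$, then $z$ lies in a $0$-hole surrounded by $F$, which $Z$ leaves. This contradicts Theorem \ref{t.gap}. So $z\in F$. Points converging to $z$ are therefore joined to the support of $\chi_n$ by paths on which $\tilde g_n-T\chi_n<0$. Until they reach that support, these paths are negative for $\tilde g_n$, and their diameters are bounded below. By (F4), $z$ lies in a negative cluster of $g$.
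\end{proof}

\begin{proof}[Proof of Theorem \ref{t.all}]
Suppose first that $u\equiv\pm\lambda$ or that $u$ is the two-arc function, and define $\Gamma$ by the third item. In this proof, high and low refer to level zero for $h$.

\smallskip\noindent{\it Limits of contour arcs lie in $\Gamma$.} Let $Z$ be a continuum in $\U$ that is both high and low and is not a point. In the two-arc case, the two sides of $\gamma$ are a $\lambda$-hole and a $(-\lambda)$-hole. By Theorem \ref{t.gap}, $Z$ lies either in $\gamma$ or in one of the sides.

Suppose that $Z$ lies in a $\lambda$-hole. By Lemma \ref{l.low}, it lies in the closed interior of one of the outermost contour loops there. The open interior of that loop is a $(-\lambda)$-hole. By Theorem \ref{t.gap}, $Z$ lies either on the loop or in its open interior. In the second case, repeat the argument with the signs reversed. Since only finitely many loops have diameter at least that of $Z$, the process stops. Thus $Z$ lies in one curve of $\Gamma$.

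\smallskip\noindent{\it Each curve of $\Gamma$ is approximated.} Consider a contour loop with inner value $-\lambda$; the other case is symmetric. By Theorem \ref{t.gap}, no high continuum joins the loop to a point inside it. By Lemma \ref{l.low} and the disjointness of the loops, no low continuum joins it to a point outside. By planar duality, every neighborhood of the loop contains, for large $n$, a negative circuit that winds around just inside it and a positive circuit that winds around just outside it. Between them lies a closed contour that separates them.

In the same way, Theorem \ref{t.gap} shows that each compact arc of $\gamma\cap\U$ is flanked by a positive path on one side and a negative path on the other. So it is followed by a contour arc.

\smallskip\noindent{\it General $u$.} For $U\Subset\U$, the last two steps identify the arcs of $\Gamma$ in $U$ from the limiting high and low continua of $T_nh$ in $U$. These arcs are therefore a measurable function of $h|_U$. For any smooth $u$, the law of $h|_U$ is equivalent to its law in the two-arc case. So the same function defines arcs for general $u$, consistently in $U$, and they join up into a family $\Gamma(h)$. Both steps above concern limits of local quantities and tolerate $o(1)$ errors. They thus remain valid for general $u$.

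\smallskip\noindent{\it Multiplicity.} We claim that no nontrivial arc of $\Gamma$ is the Hausdorff limit of two disjoint sequences of contour arcs. Work in the coordinates of $D_n$. Fix a countable dense set of numbers that almost surely are not local extreme values of either coordinate along a curve of $\psi(\Gamma)$.

If the claim fails, choose a subarc $\beta$ that crosses a small rectangle $R$, with sides from this set, between two opposite sides and avoiding the other two. By the choice of the sides, $\beta$ can be prolonged by an arbitrarily small amount so as to end strictly beyond both sides. Hence each of the two sequences contains crossings of $R$ that converge to $\beta$. Since $\beta$ is a simple arc of zero area, the area between these crossings tends to zero. This contradicts Proposition \ref{p.thin}, applied to countably many rectangles in both orientations. The claim follows, and with it the second item.

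\smallskip\noindent{\it Convergence as curves.} Let $\alpha_n$ be contour arcs or closed contours converging in the Hausdorff metric to a nontrivial subset of a curve of $\Gamma$. Retract a neighborhood of that subset onto the curve. This moves $\alpha_n$ by $o(1)$. If the retracted paths reversed direction by a fixed amount, or wound a fixed amount more than once around a loop, then two disjoint subarcs of $\alpha_n$ would converge to the same nontrivial arc. We have excluded this. So the retracted paths are within $o(1)$ of monotone paths, and closed ones wind exactly once. The first item follows by compactness, since only finitely many curves of $\Gamma$ contain arcs in $\mathcal K$ of diameter at least $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.chordal}]
The conductances are nonnegative, so $|u_n|\le\lambda$. We will use cutoffs up to the boundary. For a smooth $\chi:\overline\U\to[0,1]$, let $\chi_n$ be the piecewise affine function whose value at a vertex is the average of $\chi\circ\psi_n^{-1}$ over the adjacent triangles. By conformal invariance and the $H^1$ stability of this interpolation \cite{Cl},
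\begin{equation}\label{e.cutoff}
\sum c_{xy}(\chi_n(x)-\chi_n(y))^2\le C(\chi),
\end{equation}
where the sum is over edges with an interior endpoint. By Beurling's estimate, the triangles have uniformly small diameter in $\overline\U$.

Let $J$ be a closed arc inside the open positive half circle, and let $\Omega=\{r\xi:\xi\in J,\ 1/2\le r\le1\}$. Take $\chi=1$ near $\Omega$ and $\chi=0$ near the negative half circle. Put $w_n=\lambda-u_n$, and let $f_n\in V_n$ have the nodal values $\chi_nw_n$. Since $w_n$ is discrete harmonic and vanishes on the positive boundary,
\[
\|f_n\|_\nabla^2=\sum c_{xy}\,w_n(x)w_n(y)\,(\chi_n(x)-\chi_n(y))^2\le C .
\]
The same bound holds with the signs reversed, and for interior cutoffs. So any local weak limit of $u_n$ is a bounded harmonic function with boundary values $\pm\lambda$ on the open arcs, and thus equals $u$. By the interior estimate of \cite{SW}, the convergence is locally uniform. Hence Theorem \ref{t.all} applies.

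We claim that the probability that a path with $h_n\le0$ crosses $\Omega$ between its radial sides, within distance $s$ of the circle, tends to zero as $n\to\infty$ and then $s\to0$. On $\Omega$ we have $h_n+f_n=S_nh^0+\lambda$, and $\|f_n\|_\nabla$ is bounded. By the Cameron--Martin theorem, it suffices to prove the claim for the field $S_nh^0+\lambda$.

Let $J'$ be the middle third of $J$, and let $\Sigma$ be the set of vertices of triangles that meet the arc $(1-2s)J'$. The mass of the boundary excursions that hit $\Sigma$ is the least energy of a function in $V_n$ equal to one on $\Sigma$. This is at least the corresponding continuum capacity, and so at least $c/s$.

Let $\Sigma'$ be the set of vertices outside a fixed, slightly narrower and shallower, copy of $\Omega$. By time reversal, the mass of the excursions that visit $\Sigma'$ before $\Sigma$ is at most the effective conductance between $\Sigma$ and $\Sigma'$. By \eqref{e.cutoff}, this is bounded uniformly in $s$. Thus by (F2), except with probability $Ce^{-c/s}$, there is a positive path in $\Omega$ from $J$ to $\Sigma$. Such a path blocks the crossing, which proves the claim. The same claim holds on the negative half circle, with the signs reversed.

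Now let $Z\subset\overline\U$ be a subsequential Hausdorff limit of $\gamma_n$. By Theorem \ref{t.all}, each point of $Z\cap\U$ lies on a curve of $\Gamma$ that comes arbitrarily close to $\partial\U$. That curve must be $\gamma$. Suppose that $Z$ contained a boundary point other than $\pm1$. Since $\gamma$ stays away from that point, subarcs of $\gamma_n$ would converge to a nontrivial arc of the circle, contrary to the claim. So $Z\subset\gamma$. Since $Z$ is connected and contains $\pm1$, we have $Z=\gamma$. By the second item of Theorem \ref{t.all}, $\gamma_n$ does not reverse direction along $\gamma$ by any fixed amount. Hence $\gamma_n\to\gamma$ as curves.
\end{proof}

\section{Remark on the boundary layer}

Theorem \ref{t.all} says nothing about the parts of the contour lines that lie within distance $o(1)$ of the boundary. For mollifications, these depend on how the field is extended outside the domain. For projections the boundary layer is well defined, but we have controlled it only in the setting of Theorem \ref{t.chordal}, where nonnegative conductances give a maximum principle and an excursion representation. We expect that Theorem \ref{t.chordal} holds without the Delaunay condition, but we have not proved this. Our arguments also give no rate of convergence.

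\end{document}
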